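\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\title{\bf The Galois Group of an Euler Integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

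\begin{document}
\maketitle

\begin{abstract} \noindent
As a function of its exponents, an Euler integral satisfies a system of linear difference equations whose rank is the volume $v$ of the Newton polytope. We classify the Galois groups of these systems, for every connected support and every coefficient vector off the principal $A$-determinant. The group is $\GL_v$, with three families of exceptions. One of them is parametrized by elliptic functions and realizes the half-spin representations. We deduce that, outside two series of polytopes, the master integrals and all their derivatives in the exponents satisfy no algebraic relations beyond those of the period determinant.
\end{abstract}

\section{Introduction}

Let $A\subset\ZZ^d$ be a finite set, $P$ its convex hull, and $v$ the normalized volume of $P$. The {\em Euler integrals} attached to $A$ are
\begin{equation}\label{eq:euler}
\frac{1}{\Gamma(s+1)}\int_\gamma f_z(t)^s\,t^\nu\,\frac{{\rm d}t}{t},
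\qquad\text{where}\quad f_z(t)\,=\,\sum_{a\in A}z_at^a .
\end{equation}
They occur as hypergeometric functions, as Feynman integrals, and as marginal likelihoods \cite{MMT}. The gamma factor is a convenient normalization. Goertz, Sturmfels and Telen \cite{GST} let the exponents $(s,\nu)$ vary along with the coefficients $z$. They show that, for $s\neq0$, the integrand has $v$ distinct critical points exactly when $E_AR_A\Lambda_A\neq0$. The factors are the principal $A$-determinant \cite{GKZ}, the resonance arrangement, and their logarithmic $A$-discriminant.

We ask when the integrals themselves, as functions of $(s,\nu)$, behave generically. Their linear relations are well understood. If $E_A(z)\neq0$, then all integer shifts of \eqref{eq:euler} are combinations of $v$ {\em master integrals} over the field $K=\CC(s,\nu)$. Evaluating these on $v$ independent twisted cycles gives an invertible {\em period matrix} $Y(s,\nu)$. It solves a linear difference system, the {\em contiguity relations}, and $\det Y$ is essentially a product of gamma functions \cite{LoS}. The nonlinear relations are governed by the Galois group $G\subseteq\GL_v(\CC)$ of this system. If $G=\GL_v$, then the entries of $Y$ are algebraically independent over $K$. A smaller group signals a hidden identity, such as a quadratic relation or a determinantal formula.

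We find all $z$ where such identities exist. Throughout, $d\geq1$ and we assume:
\begin{itemize}
\item[(H)] The set $A$ affinely generates $\ZZ^d$, its affine matroid is connected, all coefficients $z_a$ are nonzero, and $E_A(z)\neq0$.
\end{itemize}
The conditions on $A$ are those of \cite{GST}, and they imply $v\geq2$. We do not assume that $z$ is generic.

Put $g=x_0f_z(x_1,\ldots,x_d)$. We call $g$ {\em bilinear} if $P$ is a product of two unimodular simplices, and {\em quadratic} if $P$ is twice a unimodular simplex. A monomial substitution then turns $g$ into $x^TZy$, or into $\frac12x^TQx$ with $Q$ symmetric. The condition $E_A(z)\neq0$ says that all minors of $Z$, or all principal minors of $Q$, are nonzero. We consider these matrices up to scaling the variables.

\begin{theorem}\label{thm:main}
Assume {\rm (H)}. Then $G=\GL_v$, except in the following cases. In each of them, $G$ contains the scalars and the derived group of $G^\circ$ is as stated.
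\begin{itemize}
\item[(a)] $g$ is bilinear, and $Z$ is a Cauchy matrix $\bigl(1/(b_i-c_j)\bigr)$ of size $(p+1)\times(q+1)$ with $p,q\geq2$. The group is the image of $\SL_{p+q}$ acting on $\wedge^p\CC^{p+q}$.
\item[(b)] $g$ is quadratic in $n\geq5$ variables, and $Q=\bigl(\dn(b_i-b_j)\bigr)$, where $\dn$ is Jacobi's elliptic function of modulus $\kappa\neq0$. The group is the image of ${\rm Spin}_{2n}$ in a half-spin representation.
\item[(c)] We are not in (a) or (b), and $g$ is bilinear with an orthogonal matrix of size $\geq3$, or quadratic with an orthogonal matrix of even size $\geq4$. The group is ${\rm Sp}_v$ or ${\rm SO}_v$.
\end{itemize}
\end{theorem}

We allow $\kappa=1$ in (b). Then $\dn=1/\cosh$, and $Q$ scales to a matrix $\bigl(1/(c_i+c_j)\bigr)$.

\begin{example}[Small forms]\label{ex:small}
For a $3\times3$ bilinear form, $v=6$. The group drops from $\GL_6$ to an orthogonal group on the hypersurface $\det(1/z_{ij})=0$, which is not a component of $E_A=0$. Quadratic forms in five variables have $v=16$ and ten moduli. On the five-parameter family (b), the dimension of $G$ drops from $256$ to $46$.

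The conic $f=1+t_1^2+t_2^2-4t_1-4t_2-4t_1t_2$ has an orthogonal matrix $Q$. The involution $x\mapsto Qx$ pairs up its four critical points, so their monodromy group has order at most $8$. Nevertheless $G=\GL_4$. Thus the critical points can be special while the integrals are not.
\end{example}

Our second result includes derivatives in the exponents, which give the coefficients of $\epsilon$-expansions in physics. Consider all nonzero meromorphic functions $y$ on $\CC^{d+1}$ whose integer shifts lie in $K\cdot y$. Let $\mathbb G$ be the field generated by these functions and their derivatives. It contains $K$, all periodic meromorphic functions, the gamma functions of integer linear forms, and $\det Y$.

\begin{theorem}\label{thm:indep}
Suppose that $P$ is neither a product of two unimodular simplices nor twice a unimodular simplex. Let $z^{(1)},\ldots,z^{(r)}$ satisfy {\rm (H)} and lie in distinct orbits under scaling $f$ and the variables $t_i$. Omit one entry from each of their period matrices. The remaining $r(v^2-1)$ integrals, together with all their partial derivatives of all orders in $(s,\nu)$, are algebraically independent over $\mathbb G$.
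\end{theorem}

The model for Theorem \ref{thm:main} is the work of Beukers and Heckman \cite{BH} on ${}_nF_{n-1}$, where the exponents are fixed and $z$ varies. The difference equations go back to Aomoto \cite{Aom} and to Loeser and Sabbah \cite{LoS}. Their group $G$ is the counterpart of the convolution group of Gabber and Loeser \cite{GL}, which controls the distribution of character sums \cite{FFK,K12}. Katz \cite{K12} computed many such groups on the one-dimensional torus, and Ji \cite{Ji} treated hypersurfaces with certain Newton polytopes. The closest theorem in spirit is that of Lawrence and Sawin \cite{LaS} on smooth hypersurfaces in abelian varieties. We borrow from Kr\"amer \cite{Kr} the idea that critical points behave like weights. Theorem \ref{thm:indep} is an analogue of H\"older's theorem on the gamma function, and its deduction follows the approach of Hardouin and Singer \cite{HS}.

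The paper is organized as follows. Section \ref{sec2} presents the contiguity relations as an explicit module. In Section \ref{sec3} we diagonalize this module at infinity, away from the logarithmic discriminant, and we show that the derived Lie algebra of $G$ is simple. In Section \ref{sec4} each facet of $P$ yields a cocharacter of $G$, and this reduces the problem to bilinear and quadratic forms. Section \ref{sec5} finds the exceptional matrices. Section \ref{sec6} constructs their identities and completes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:indep} is proved in Section \ref{sec7}, and Section \ref{sec8} gives applications.

\section{Contiguity Relations}\label{sec2}

Let $\LL=\ZZ^{d+1}$, graded by $\deg m=m_0$. We identify $a\in A$ with $(1,a)\in\LL$, so $g=\sum z_ax^a$ is a function on the torus $\TT={\rm Spec}\,\CC[\LL]$. Write $\mu=(s,-\nu)$ and $\theta_j=x_j\,\partial/\partial x_j$. For $m\in\LL$, let $\sigma_m$ be the shift $c(\mu)\mapsto c(\mu-m)$ of $K$, and let $\partial_m$ be the derivative in direction $m$. A {\em difference module} is a finite-dimensional $K$-vector space with a semilinear action of $\LL$. A {\em twist} of it is its tensor product with a module of rank one.

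Let $\mu_j$ act on $\CC[\LL]e^g$ as $\theta_j$. Our main object is the algebraic Mellin transform
\[ M\,=\,K\otimes_{\CC[\mu]}\CC[\LL]e^g, \]
on which $m\in\LL$ acts by multiplication with $x^m$. Integrating out $x_0$ gives the map
\[ x^me^g\ \mapsto\ \frac{\Gamma(s+1)}{\Gamma(s+1-m_0)}\,f_z^{-m_0}\,t_1^{m_1}\cdots t_d^{m_d}\,\frac{{\rm d}t}{t}. \]
It carries the relations defining $M$ to those defining the top twisted cohomology of $(\CC^*)^d\setminus V(f_z)$. Hence $M$ is a twist of the contiguity module in \cite{MT}, and the integrals \eqref{eq:euler} are its solutions. Even without (H), the rank of $M$ is the absolute Euler characteristic of that variety \cite{LoS,MT}, which is at most $v$ \cite{ABB}.

For each facet $F$ of $P$, let $h_F$ be the primitive linear form on $\LL$ that vanishes on $F$ and is nonnegative on $P$. Let $v_F$ be the normalized volume of $F$. The monomials $x^m$ with all $h_F(m)\geq0$ span a normal graded ring $R$. We make it a $\CC[\mu]$-algebra via $\mu_j\mapsto\theta_jg$. We also use the submodule $\cR=Re^g$ of $\CC[\LL]e^g$. Part (1) below is classical; compare \cite{Ado}.

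\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(1)] The ring $R$ is free of rank $v$ over $\CC[\mu]$. Any homogeneous basis of $R$, multiplied by $e^g$, is a basis of $\cR$ and of $M$.
\item[(2)] Let $x^m\in R$. The localization of $\cR/x^m\cR$ at a height one prime is zero, unless the prime is generated by $h_F(\mu)-j$ for an integer $0\leq j<h_F(m)$. In that case it is a vector space of dimension $v_F$ over the residue field.
\end{itemize}
\end{lemma}

\begin{proof}
Since $E_A(z)\neq0$, the $\theta_jg$ are a homogeneous system of parameters of $R$. This ring has degree $v$ and is Cohen--Macaulay by Hochster's theorem, so it is free of rank $v$. It is the associated graded module of $\cR$ for the degree filtration. Hence its basis lifts to $\cR$.

For an integer vector $c=(c_F)$, let $\cR(c)$ be the span of all $x^me^g$ with $h_F(m)\geq c_F$ for every $F$. We have
\[ h_F(\theta)\,x^me^g\,=\,h_F(m)\,x^me^g+\sum_a z_ah_F(a)\,x^{m+a}e^g. \]
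So $\cR(c)/\cR(c+1_F)$ is killed by $h_F(\mu)-c_F$. This gives $M=K\otimes\cR$. It also shows that the localization of $\cR(c)$ at $h_F(\mu)-j$ depends only on whether $c_F\leq j$, and that the other localizations in height one do not depend on $c$. After multiplying by a monomial, (2) reduces to the quotient $\cR/\cR(1_F)$. This is the module $\cR$ for the restriction of $g$ to $F$. The first paragraph shows that it is free of rank $v_F$ over $\CC[\mu]/\langle h_F\rangle$.
\end{proof}

Let $G\subseteq\GL(V)$, with $V=\CC^v$, be the Galois group of $M$, and let $\fg$ be the derived algebra of ${\rm Lie}(G)$. A {\em tensor construction} is a finite direct sum of tensor products of copies of $M$ and $M^\vee$. We need two facts. The first is standard Picard--Vessiot theory; see \cite{And} and \cite[Section 6]{HS}.
\begin{itemize}
\item[(G1)] The Picard--Vessiot ring of $M$ is the coordinate ring of a $G$-torsor over $K$. A point of this torsor over a field $\Omega$ identifies $M\otimes\Omega$ with $V\otimes\Omega$. Submodules of tensor constructions then correspond to $G$-stable subspaces, and $G(\Omega)$ is their common stabilizer.
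\item[(G2)] The quotient of the torsor by $G^\circ$ consists of $K$-rational points.
\end{itemize}
To see (G2), note that the quotient defines a finite cover of $\CC^{d+1}$ on which $\LL$ acts. Its branch locus is invariant under $\LL$, and hence empty. So the cover is trivial.

\section{Critical Points as Weights}\label{sec3}

With $x_0=s/f_z$, the critical equations of \cite{GST} read $\theta_jg(x)=\mu_j$ for $j=0,\ldots,d$. By Lemma \ref{lem:lattice}, they make $\CC(x)$ an extension of $K$ of degree $v$. Let $K'$ be its Galois closure and $\Pi={\rm Gal}(K'/K)$. This group permutes the critical points $\xi_1,\ldots,\xi_v\in\TT(K')$ transitively. Each $\xi_i^m$ is homogeneous of degree $\deg m$ in $\mu$.

Each $\xi_i$ is a generic point of $\TT$, and $g(\xi_i)=s$. Therefore:
\begin{equation}\label{eq:rigid}
\text{if $c\in\TT(\CC)$ and $c\,\xi_i$ is critical for $\tilde g$, then $\tilde g(cx)=g(x)$.}
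\end{equation}
Since $A$ generates $\LL$, it follows that $\xi_i/\xi_j$ is not constant for $i\neq j$. We also have
\begin{equation}\label{eq:sym}
\partial_{m'}\log\xi_i^m\,=\,\partial_m\log\xi_i^{m'},
\end{equation}
because this bilinear form is inverse to the toric Hessian $\sum_az_a\xi_i^a\,a\otimes a$.

The next lemma refines the degeneration of Matsubara-Heo and Telen \cite{MT}. Let $K'_0$ be the field of elements of degree zero in $K'$. Let $\cO$ be either $K_0'$, or the completed local ring of $\PP^d$ at a point with $s\neq0$ that has $v$ distinct critical points. By \cite[Theorem 1.2]{GST}, these are the points where $R_A\Lambda_A\neq0$. The shifts $\sigma_m=\exp(-\partial_m)$ act on $\cO[[1/s]]$, trivially modulo $1/s$.

\begin{lemma}\label{lem:split}
The module $\cR\otimes\cO((1/s))$ has a basis $\mathbf e_1,\ldots,\mathbf e_v$ such that
\[ x^m\,\mathbf e_i\,=\,\xi_i^m\,\bigl(1+O(1/s)\bigr)\,\mathbf e_i\qquad\text{for all }m\in\LL. \]
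\end{lemma}

\begin{proof}
Let $b$ run over a homogeneous basis of $R$. The elements $s^{-\deg b}\,be^g$ span a lattice over $\cO[[1/s]]$. It is stable under the commuting semilinear operators $s^{-1}x^a$ for $a\in A$. Modulo $1/s$, these are simultaneously diagonal, with units $\xi_i^a/s$ as eigenvalues. At the closed point of $\cO$ the eigenvalues separate the indices $i$. For one operator, group the indices by its eigenvalues at that point. The resulting decomposition lifts uniquely to a stable decomposition of the lattice, because at each order in $1/s$ we only divide by differences of eigenvalues from distinct groups. By uniqueness, the other operators preserve it. Repeat this for all $a\in A$.
\end{proof}

Put $\hat K=K'_0((1/s))$. The {\em leading term} of a rank one module over $\hat K$ is the point of $\TT(K')$ given by the top degree terms of its multipliers. It is an isomorphism invariant, since $\sigma_m(c)/c=1+O(1/s)$ for $c\in\hat K^*$. Thus the lines $L_i=\hat K\mathbf e_i$ are pairwise non-isomorphic. They are therefore unique, and $\Pi$ permutes them. Fix an algebraic closure $\Omega$ of $\hat K$, and use (G1) to write $G(\Omega)$ in the basis $\mathbf e_i$.

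\begin{proposition}\label{prop:torus}
The group $G$ contains the scalars, and $G^\circ$ is irreducible on $V$. The lines $L_i$ are the weight spaces of a maximal torus $T$. Their weights $\omega_i$ are distinct, and
\begin{equation}\label{eq:weights}
\textstyle\sum_i n_i\omega_i=0\quad\text{implies}\quad\prod_i\xi_i^{n_i}=1\qquad(n_i\in\ZZ).
\end{equation}
The group $\Pi$ acts by automorphisms of the root system, preserving each simple factor.
\end{proposition}

\begin{proof}
Over $\hat K$, a tensor construction is a direct sum of lines. Any submodule is the sum of its intersections with the isotypic components. The matrix ${\rm diag}(\xi_1^m,\ldots,\xi_v^m)$ acts on each component by a scalar, namely the $m$th power of its leading term. So this matrix lies in $G(\Omega)$. Let $D$ be the Zariski closure of these matrices for $m\in\LL$. The characters that vanish on $D$ are the multiplicative relations among the $\xi_i$. These have $\sum n_i=0$ by homogeneity, so $D$ contains the scalars. No $\xi_i/\xi_j$ with $i\ne j$ is torsion, so $D^\circ$ has distinct weights.

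By (G2), every $G^\circ$-stable complex subspace of $V$ or of ${\rm End}(V)$ spans a space over $\Omega$ that is stable under ${\rm Aut}(\Omega/K)$. In the case of $V$, this space is also a sum of lines $L_i$. As $\Pi$ is transitive, $G^\circ$ is irreducible, and hence reductive. The centralizer $T$ of $D^\circ$ in $G^\circ$ is diagonal, so it is a maximal torus. An element of $D$ centralizes $T$, so it acts on $G^\circ$ as conjugation by an element of $T$. Schur's lemma gives $D\subseteq T$, and this is \eqref{eq:weights}. Finally, lifts of $\Pi$ to ${\rm Aut}(\Omega/K)$ preserve $T$ and each simple ideal of $\fg$.
\end{proof}

We now follow the critical points to the toric boundary. Let $w$ be a valuation of $K'$ extending the order of vanishing along an irreducible polynomial in $\CC[\mu]$. Through $\xi_i$, it defines a height one prime of $R$. All monomials are units there, unless this is the prime of a facet $F$. That prime lies over $h_F(\mu)$, with residue degree $v_F$ and ramification index $e_F=\min\{h_F(a):a\in A\setminus F\}$. Hence $w(\xi_i^m)=0$ unless $w$ lies over some $h_F(\mu)$, and then
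\begin{equation}\label{eq:val}
w(\xi_i^m)\,=\,\lambda^w_i\,h_F(m)/e_F,\qquad\text{where $\lambda^w\in\{0,1\}^v$ has $e_Fv_F$ ones.}
\end{equation}
Taking norms and then degrees gives
\begin{equation}\label{eq:norm}
\prod_i\xi_i^m\,=\,{\rm const}\cdot\prod_Fh_F(\mu)^{v_Fh_F(m)}
\qquad\text{and}\qquad\sum_Fv_F\,h_F(m)\,=\,v\deg m .
\end{equation}
We have $e_Fv_F<v$. Otherwise the second identity would put every $a\in A\setminus F$ on all other facets, so $a$ would be unique and a coloop. Thus $\lambda^w$ is not constant. By \eqref{eq:weights}, it is a cocharacter of $T$.

Let $U_F\subset\QQ^v$ be the span of the vectors $\lambda^w$ minus their means, for $w$ over $h_F(\mu)$. These vectors form one $\Pi$-orbit. An element of $K'_0$ that is a unit at every $w$ is constant. Therefore:
\begin{equation}\label{eq:unit}
\textstyle\text{if $\sum n_i=0$ and $(n_i)\perp U_F$ whenever $h_F(m)\neq0$, then $\prod_i\xi_i^{n_im}\in\CC^*$.}
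\end{equation}

\begin{lemma}\label{lem:conn}
Partition the facets into two nonempty classes, and let $U_1,U_2$ be the sums of the spaces $U_F$ over these classes. Then $U_1\cap U_2\neq0$.
\end{lemma}

\begin{proof}
Suppose not. Choose a $\Pi$-equivariant projection $(\pi_{ij})$ of $\QQ^v$ onto $U_1$ that kills $U_2$ and the constant vectors. For sufficiently divisible $m\in\LL$, put
\[ y\,=\,\prod_j\xi_j^{\pi_{1j}m}\cdot\prod_{F\text{ in class }1}h_F(\mu)^{v_Fh_F(m)/v}. \]
This is fixed by the stabilizer of $\xi_1$, so it is a rational function of $\xi_1$. By \eqref{eq:val}, we have $w(y)=w(\xi_1^m)$ over the facets in class 1, and $w(y)=0$ for all other $w$. So $y$ is a constant times a monomial $\xi_1^{m'}$, where $h_F(m')$ equals $h_F(m)$ in class 1 and zero in class 2. It follows that $\LL\otimes\QQ=W_1\oplus W_2$, where $W_1$ is the common kernel of the $h_F$ in class 2, and vice versa. Both summands are nonzero.

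Take $m\in W_1$ and $m'\in W_2$, and view \eqref{eq:sym} as a vector indexed by $i$. Its mean is zero by \eqref{eq:norm}. By \eqref{eq:unit}, the left side lies in $U_1\otimes K'$ and the right side lies in $U_2\otimes K'$. So it vanishes. Hence the Hessian $\sum z_ax^a\,a\otimes a$ is block diagonal. This forces $A\subset W_1\cup W_2$, which contradicts connectedness.
\end{proof}

\begin{corollary}\label{cor:simple}
The Lie algebra $\fg$ is simple.
\end{corollary}

\begin{proof}
It is semisimple and nonzero. If it is not simple, then $V=V_1\otimes V_2$ with $\dim V_1,\dim V_2\geq2$. The critical points are indexed by pairs $(i,j)$, compatibly with $\Pi$. Each $\lambda^w$ is a function of $i$ plus a function of $j$. It takes only two values, so it depends on only one index. This divides the facets into two classes with $U_1\cap U_2=0$. By Lemma \ref{lem:conn}, one class is empty, say the second. Then $\xi_{ij}/\xi_{ij'}$ is constant by \eqref{eq:unit}, a contradiction.
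\end{proof}

\section{The Resonance Arrangement}\label{sec4}

The singularities of $M$ lie on integer translates of the hyperplanes $h_F(\mu)=0$. We study them along a line. Fix $m\in\LL$ with all $h_F(m)>0$, and write $\mu=\mu'+\tau m$ with $\deg\mu'=0$. Then $\sigma_m$ fixes $\mu'$ and sends $\tau$ to $\tau-1$. Let $\FF$ be an algebraic closure of $\CC(\mu')$.

Torsors under connected linear groups over $\FF(\tau)$ are trivial, by Steinberg's theorem \cite{St}. So (G1) and (G2) give a basis of $M\otimes\FF(\tau)$ in which $x^m$ has a matrix $B(\tau)\in G(\FF(\tau))$. The matrix of $x^{rm}$ is
\[ B_r\,=\,B(\tau)\,B(\tau-1)\cdots B(\tau-r+1). \]
This basis generates $\cR$ at all but finitely many points $\tau=c$. If it does so at both $c$ and $c-r$, then the elementary divisors of $B_r$ at $c$ are those of $x^{rm}\cR\subset\cR$.

The points where $h_F(\mu)\in\ZZ$ form $h_F(m)$ cosets of $\ZZ$ in $\FF$, and distinct facets give distinct cosets. In any coset, choose $c$ far to the right and then $r$ large. By Lemma \ref{lem:lattice}, the exponents of the elementary divisors of $B_r$ at $c$ are
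\begin{equation}\label{eq:divisors}
(\underbrace{1,\ldots,1}_{v_F},0,\ldots,0)\ \text{ if the coset belongs to $F$,}\qquad(0,\ldots,0)\ \text{ if it belongs to no facet.}
\end{equation}
Multiply $B_r$ by a constant matrix to move it into $G^\circ$. The Cartan decomposition over $\FF((\tau-c))$ now shows that the first vector in \eqref{eq:divisors} lists the weights of a cocharacter of $G$.

The irreducible representations of simple Lie algebras in which a semisimple element has exactly two eigenvalues are classified \cite[\S3 and Annexe]{Ser}. Up to automorphisms, $(\fg,V)$ is one of the following:
\begin{itemize}
\item[(i)] the standard representation of $\mathfrak{sl}_v$;
\item[(ii)] the representation $\wedge^k\CC^N$ of $\mathfrak{sl}_N$, with $2\leq k\leq N/2$;
\item[(iii)] the standard representation of $\mathfrak{sp}_v$ or $\mathfrak{so}_v$, with $v\geq4$ even;
\item[(iv)] the spin representation of $\mathfrak{so}_{2n-1}$, with $n\geq4$;
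\item[(v)] a half-spin representation of $\mathfrak{so}_{2n}$, with $n\geq5$.
\end{itemize}
In (ii), the element has multiplicities $1$ and $N-1$ on $\CC^N$, so $v_F/v$ is $k/N$ or $1-k/N$. In (iii)--(v) the two multiplicities on $V$ are equal, so $v_F/v=1/2$. In (v), the element is proportional to a coordinate vector of the standard Cartan subalgebra. In case (i) we have $G=\GL_v$.

\begin{proposition}\label{prop:forms}
If $G\neq\GL_v$, then $\sum_Fh_F(a)=2$ for all $a\in A$. This identity implies that $g$ is bilinear or quadratic.
\end{proposition}

\begin{proof}
If all $v_F$ equal $v/2$, then the identity follows from \eqref{eq:norm}. It remains to treat (ii) with $k<N/2$. Let $h_+$ be the sum of the $h_F$ with $v_F/v=k/N$, and let $h_-$ be the sum of the others. We claim that
\begin{equation}\label{eq:congruence}
h_+(a)\,\equiv\,h_-(a)\pmod N\qquad\text{for all }a\in A.
\end{equation}
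Choose $m\equiv a$ modulo $N$ as above, such that there are $v$ distinct critical points at $\mu=m$. No outer automorphism preserves $\wedge^k\CC^N$, so $G$ is generated by the scalars and the image of $\SL_N$. Thus $B$ is a scalar times $\wedge^kb$ for some $b\in\GL_N(\FF(\tau))$. Define $b_r$ in the same way as $B_r$. For $c$ and $r$ as in \eqref{eq:divisors}, the order of $\det b_r$ at $c$ is the sum of the orders of $\det b$ over the coset. The elementary exponents of $b_r$ are all equal, except that on a coset of $F$ one of them is larger or smaller by $1$. It is larger exactly when $v_F/v=k/N$. Summing over cosets gives
\[ \deg\det b\,\equiv\,h_+(m)-h_-(m)\pmod N. \]

We now look at $\tau=\infty$. Let $\cO$ be the completed local ring of $\PP^d$ at $m$. The substitution $\mu=\mu'+\tau m$ embeds $\cO[[1/s]]$ in $\FF[[1/\tau]]$, compatibly with $\sigma_m$. By Lemma \ref{lem:split} and the uniqueness of the lines $L_i$, the maximal torus $T$ is defined and split over $\FF((1/\tau))$. So it is conjugate over this field to the standard torus. The conjugation replaces $b$ by a matrix $u^{-1}b\,\sigma_m(u)$, without changing $\deg\det b$. The new matrix $B$ is diagonal, and all its diagonal entries have degree $\deg m$. Hence the new $b$ is diagonal with entries of equal degree. So $N$ divides $\deg\det b$, and \eqref{eq:congruence} follows.

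By \eqref{eq:norm}, we have $k\,h_+(a)+(N-k)\,h_-(a)=N$. The only solutions in nonnegative integers are $(1,1)$ and possibly $(N/k,0)$. The latter violates \eqref{eq:congruence}. This proves the identity.

For the second assertion, embed $\LL$ by the forms $h_F$. Then $A$ becomes the edge set of a graph on the facets, with loops allowed. The graph is connected because the matroid is. If it is bipartite, then $\LL$ consists of the integer vectors with equal sums on the two sides. Otherwise $\LL$ consists of the vectors with even sum. The cone over $P$ is cut out of $\LL\otimes\mathbb R$ by the nonnegative orthant. So $P$ is a product of two unimodular simplices, or twice one.
\end{proof}

\section{Bilinear and Quadratic Forms}\label{sec5}

Let $g=\frac12x^TQx$ be quadratic in $n$ variables. Then $\TT=(\CC^*)^n/\{\pm1\}$ and $v=2^{n-1}=2v_F$. The graph of nonzero entries of $Q$ is connected. Writing $u_1,\ldots,u_n$ for the forms $h_F(\mu)$, the critical equations are
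\begin{equation}\label{eq:scaling}
x_i\,(Qx)_i\,=\,u_i\qquad\text{for }i=1,\ldots,n.
\end{equation}
A bilinear form of size $(p+1)\times(q+1)$ has the same equations, with $Q=\left[\begin{smallmatrix}0&Z\\Z^T&0\end{smallmatrix}\right]$. Here $v=\binom{p+q}{p}$, and $v_F/v$ is $p/(p+q)$ or $q/(p+q)$.

We compare these numbers with the list in Section \ref{sec4}, noting that $\binom{2k}{k}$ is not a power of two for $k\geq2$. In case (ii), $g$ is bilinear with $\{p,q\}=\{k,N-k\}$. In case (iii), $g$ is quadratic or $p=q$. In cases (iv) and (v), $g$ is quadratic in $n$ variables.

We write points of $\TT$ as diagonal matrices when convenient. The formulas for $Z$ and $Q$ below are first obtained with parameters in $\Omega$. The Nullstellensatz then gives parameters in $\CC$.

\begin{proposition}\label{prop:orth}
In case (iii), the matrix of $g$ can be scaled to be orthogonal.
\end{proposition}

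\begin{proof}
The weights come in pairs with a common sum. By \eqref{eq:weights}, the critical points come in pairs $\xi,\xi'$ with a common product. By \eqref{eq:norm}, that product is $cu$ for some $c\in\TT(\CC)$. So $c^{-1}\xi'=u/\xi=Q\xi$, and this point is critical for $Q^{-1}$. Now \eqref{eq:rigid} gives $cQc=Q^{-1}$, so $c^{1/2}Qc^{1/2}$ is orthogonal.
\end{proof}

The remaining cases rest on two observations. First, if $\xi$ and $\eta\xi$ both solve \eqref{eq:scaling}, then
\begin{equation}\label{eq:kernel}
(Q-\eta Q\eta)\,\xi\,=\,0.
\end{equation}
Second, the critical points form a finite linear section of the Veronese or Segre variety. By B\'ezout's theorem, a subvariety of degree $\delta$ contains at most $\delta$ of them. In the quadratic case, a linear subspace of codimension $j$ therefore contains at most $2^{n-1-j}$ critical points.

\begin{proposition}\label{prop:cauchy}
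In case (ii), $Z$ scales to a Cauchy matrix. In case (iv), $Q$ scales to a matrix $\bigl(1/\cosh(b_i-b_j)\bigr)$. The latter conclusion holds whenever $g$ is quadratic and ${\rm rank}(Q-\eta Q\eta)\leq1$ for some $\eta\neq1$ in $\TT(\Omega)$.
\end{proposition}

\begin{proof}
In (ii), a root is the difference of $\binom{p+q-2}{p-1}$ pairs of weights. By \eqref{eq:weights}, that many critical points satisfy \eqref{eq:kernel} for one $\eta=(\eta',\eta'')\neq1$. If $Z-\eta'Z\eta''$ has rank $\rho\geq1$, then they lie on $\PP^{p-\rho}\times\PP^{q-\rho}$, of degree $\binom{p+q-2\rho}{p-\rho}$. Hence $\rho=1$, say $z_{ij}(1-\eta_i'\eta_j'')=\ell_i'\ell_j''$. Suppose that some $\ell'_i$ is zero. Then $\eta''$ is scalar. Any two rows of $Z$ are independent, so $Z-\eta'Z\eta''$ has only one nonzero row. Its left kernel then misses the torus, contrary to \eqref{eq:kernel}. So no $\ell_i'$ vanishes, and likewise no $\ell_j''$. This is the Cauchy form.

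In (iv), a short root is the difference of $2^{n-2}$ pairs of weights. So $Q-\eta Q\eta$ has rank at most one for some $\eta\neq1$. Write $Q_{ij}(1-\eta_i\eta_j)=\ell_i\ell_j$. Since $Q_{ii}\neq0$, we have $\ell_i=0$ exactly when $\eta_i^2=1$. Hence $\ell_i=0\neq\ell_j$ implies $Q_{ij}=0$. By connectedness, either no $\ell_i$ vanishes or all do. The latter would give $\eta=1$ in $\TT$. Now put $\eta_i=\tanh b_i$.
\end{proof}

\begin{proposition}\label{prop:elliptic}
In case (v), $Q$ scales to $\bigl(\dn(b_i-b_j)\bigr)$ for some modulus $\kappa\neq0$.
\end{proposition}

\begin{proof}
We scale so that $Q_{ii}=1$, and we proceed in five steps.

\smallskip\noindent{\em Step 1: Labels.}
The weights are $\omega_0+\frac12\sum_\alpha\epsilon_\alpha\chi_\alpha$, where $\epsilon\in\{\pm1\}^n$ has an even number of minus signs. By \eqref{eq:weights}, the critical points define a homomorphism from the weight lattice to the divisible group $\TT(\Omega)$. Extend it to the vectors $\chi_\alpha$, and call their images $\eta_\alpha$. We obtain points $\xi_\epsilon$ for odd $\epsilon$ as well. We use signed indices, with $\eta_{-\alpha}=\eta_\alpha^{-1}$.

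Each $\lambda^w$ has the form $(1\pm\epsilon_\alpha)/2$. So $U_F$ is spanned by the functions $\epsilon_\alpha$, for $\alpha$ in one $\Pi$-orbit $I\subseteq\{1,\ldots,n\}$. By Lemma \ref{lem:conn}, the orbit is the same for all $F$. If two indices $\alpha,\beta$ were outside $I$, then $\eta_\alpha\eta_\beta$ would be a constant ratio of critical points, by \eqref{eq:unit}. So $|I|\geq n-1$. By \eqref{eq:val}, for each $\alpha\in I$ and each $i$, there is a valuation for which $\eta_{\alpha,i}$ is the only non-unit among the coordinates of $\eta_1,\ldots,\eta_n$. Hence, for $i\neq j$, each of $x_i^2$, $x_ix_j$, $x_i/x_j$ takes distinct values at the $2|I|\geq8$ points $\eta_{\pm\alpha}$ with $\alpha\in I$.

\smallskip\noindent{\em Step 2: Relations.}
An {\em $(i,j)$-relation} is a nonzero $\Omega$-linear combination of
\[ 1,\quad (x_ix_j)^{\pm1},\quad (x_i/x_j)^{\pm1} \]
that vanishes at those points. We claim that such a relation is unique up to a scalar, involves all four nonconstant monomials, and is even or odd under $x\mapsto x^{-1}$.

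View it as a Laurent polynomial in $x_ix_j$ and $x_i/x_j$. Its Newton polygon lies in a diamond of normalized area four. If the polygon is a segment, or if the polynomial is reducible, then its curve is a union of at most two level sets of $x_i^2$, $x_j^2$, $x_ix_j$ or $x_i/x_j$. Step 1 excludes this. So the curve is irreducible and the polygon is two-dimensional. Two different such curves meet in at most four points, so the curve is unique. It is then stable under inversion. Its polygon is centrally symmetric, so it is the whole diamond. The claim follows.

\smallskip\noindent{\em Step 3: Hyperplanes.}
In this step and the next, $\alpha,\beta,\gamma,\delta$ are signed indices with distinct absolute values. Put $Q_\alpha=\eta_\alpha Q\eta_\alpha$. Let $O_\alpha$ be the set of odd points $\xi_\epsilon$ for which $\epsilon_{|\alpha|}$ and $\alpha$ have opposite signs. Then $\eta_\alpha O_\alpha$ consists of $2^{n-2}$ critical points, so the B\'ezout bound applies to $O_\alpha$. Write $O_{\alpha\beta}=O_\alpha\cap O_\beta$, and so on.

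By \eqref{eq:kernel}, the space $N_{\alpha\beta}=\ker(Q_\alpha-Q_\beta)$ contains the $2^{n-3}$ points of $O_{\alpha\beta}$. So it has codimension at most two. By Proposition \ref{prop:cauchy}, we may assume that the codimension is always two. Then $N_{\alpha\beta}\cap O_\alpha=O_{\alpha\beta}$, so $N_{\alpha\beta}\neq N_{\alpha\gamma}$. The intersection of these two spaces contains the $2^{n-4}$ points of $O_{\alpha\beta\gamma}$. So it has codimension three, and $N_{\alpha\beta}+N_{\alpha\gamma}$ is a hyperplane. The two spaces meet $N_{\alpha\delta}$ in distinct hyperplanes of $N_{\alpha\delta}$, because $O_{\alpha\beta\delta}\neq O_{\alpha\gamma\delta}$ for $n\geq5$. So their sum contains $N_{\alpha\delta}$, and likewise $N_{\alpha,-\delta}$. Hence $O_\alpha$ spans a hyperplane $\{\ell_\alpha=0\}$, equal to $N_{\alpha\beta}+N_{\alpha\gamma}$ for all $\beta,\gamma$.

\smallskip\noindent{\em Step 4: A companion form.}
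Suppose that $\ell_\alpha$ and $\ell_\beta$ are proportional. Their hyperplane $H$ contains $N_{\gamma\alpha}+N_{\gamma\beta}$, and repeating this shows that all $2n$ hyperplanes equal $H$. On $H$, the forms $Q_\alpha-Q_\beta$, $Q_\beta-Q_\gamma$, $Q_\gamma-Q_\alpha$ are multiples of the squares of three pairwise independent linear forms. They sum to zero, so they vanish. Thus all $Q_\alpha$ agree on $H$. Choose a nonzero vector in $H$ with only two coordinates $c_i,c_j$ possibly nonzero. Then $c_i^2x_i^2+2Q_{ij}c_ic_jx_ix_j+c_j^2x_j^2$ takes the same value at all $\eta_\alpha$. Subtracting this value and dividing by $x_ix_j$ gives a relation without the monomial $x_ix_j$. This contradicts Step 2.

Hence $N_{\alpha\beta}=\{\ell_\alpha=\ell_\beta=0\}$, and $\ell_\alpha,\ell_\beta,\ell_\gamma$ are independent. Now $Q_\alpha-Q_\beta$ is a form of rank two in $\ell_\alpha,\ell_\beta$. Since the three differences sum to zero, its mixed term vanishes, and its coefficient of $\ell_\alpha^2$ does not depend on $\beta$. After rescaling the $\ell_\alpha$, we obtain a symmetric matrix $Q'$ with
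\begin{equation}\label{eq:companion}
Q_\alpha-Q'\,=\,\ell_\alpha\ell_\alpha^T\qquad\text{for all signed indices }\alpha.
\end{equation}

\smallskip\noindent{\em Step 5: The addition formula.}
Put $q_i=Q'_{ii}$. A principal $2\times2$ minor of \eqref{eq:companion} gives the $(i,j)$-relation
\[ (Q_{ij}^2-1)\,x_ix_j+\frac{(Q'_{ij})^2-q_iq_j}{x_ix_j}+q_j\frac{x_i}{x_j}+q_i\frac{x_j}{x_i}-2Q_{ij}Q'_{ij}. \]
It is nonzero because $Q_{ij}^2\neq1$. By Step 2, we have $q_i=\pm q_j\neq0$, with the minus sign exactly when the relation is odd. An odd relation exists exactly when the functions $(x_i^2-1)/(x_i^2+1)$ and $(x_j^2-1)/(x_j^2+1)$ are proportional on our points. Proportionality is transitive, so $q_i=q_j=-q_l$ is impossible for distinct $i,j,l$. Hence all $q_i$ equal one number $\kappa\neq0$.

Fix $\alpha\in I$ and put $S_i=\eta_{\alpha,i}/\sqrt\kappa$, $\,C_i=\ell_{\alpha,i}/\sqrt{-\kappa}$, $\,D_i=\eta_{\alpha,i}\,\ell_{-\alpha,i}$. The diagonal of \eqref{eq:companion} gives $C_i^2=1-S_i^2$ and $D_i^2=1-\kappa^2S_i^2$. Subtracting the equations \eqref{eq:companion} for $\alpha$ and $-\alpha$ gives
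\[ Q_{ij}\,=\,\frac{D_iD_j+\kappa^2S_iS_jC_iC_j}{1-\kappa^2S_i^2S_j^2}. \]
The denominator is nonzero by Step 1. Specialize to $\CC$. If $\kappa^2\neq1$, then $(S_i,C_i,D_i)=(\sn b_i,\cn b_i,\dn b_i)$ for some $b_i$, and the right side is $\dn(b_i-b_j)$. If $\kappa^2=1$, then $D_i=\pm C_i$. Changing the signs of $S_i$ and $C_i$ together, we may assume $D_i=C_i$. Then $Q_{ij}=C_iC_j/(1-S_iS_j)$, and we put $S_i=\tanh b_i$.
\end{proof}

\section{Exceptional Identities}\label{sec6}

A coincidence among critical points need not come from an identity among integrals, as Example \ref{ex:small} shows. We now decide which ones do. Write $M_Q$ for the module of the form with matrix $Q$. Scaling the variables changes it by a twist. In the quadratic case, the monomials of odd degree span a second module $M^{\odd}=x_1M$. It arises from $M$ by translating $u_1$ by one, so it has the same Galois group.

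\begin{lemma}\label{lem:dual}
Suppose that $Q$ is orthogonal. If $g$ is bilinear, or quadratic with $n$ even, then $M^\vee$ is a twist of $M$. If $g$ is quadratic with $n$ odd, then $M^\vee$ is a twist of $M^{\odd}$.
\end{lemma}

\begin{proof}
The Fourier transform $x_i\mapsto\partial/\partial x_i$, $\,\partial/\partial x_i\mapsto-x_i$ identifies the modules $\cR$ for $Q$ and for $-Q^{-1}$. It sends $\theta_i$ to $-\theta_i-1$, and it sends $x^m$ to $x^{-m}$ times a polynomial in $\theta$. Hence $M_Q$ is a twist of the pullback of $M_{Q^{-1}}$ under $u\mapsto-u-(1,\ldots,1)$. The intersection pairing on twisted cohomology is perfect and compatible with shifts \cite[Section 4]{MT}. So the pullback under $u\mapsto-u$ is a twist of the dual. Finally, $(1,\ldots,1)$ lies in $\LL$ unless $g$ is quadratic with $n$ odd.
\end{proof}

\begin{lemma}\label{lem:parity}
If $g$ is quadratic, then $M^{\odd}$ is not a twist of $M$.
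\end{lemma}

\begin{proof}
By Lemma \ref{lem:lattice}, the module $\det M$ has the solution $\prod_i\Gamma(-u_i)^{v/2}$ times an exponential. So $\det M^{\odd}\simeq\det M$. If $M^{\odd}\simeq M\otimes L$, then $L^{\otimes v}$ is trivial. By (G2), $L$ is trivial on a sublattice of finite index. On that sublattice, leading terms show that each line $L_i$ is isomorphic to its translate in $u_1$. Let $\phi$ be the top degree term of an element of $\hat K^*$ giving this isomorphism. Comparing the multipliers to first order in $1/s$, and using \eqref{eq:sym}, gives
\[ \pm\,\partial_m\log\phi\,=\,\frac{\partial}{\partial u_1}\log\xi_i^m\,=\,\partial_m\log\xi_{i,1} \]
for all $m$ in the sublattice. So $\phi^{\pm1}$ is a constant times the coordinate $\xi_{i,1}$. But $\phi$ has integer degree in $\mu$, while $\xi_{i,1}$ has degree $1/2$.
\end{proof}

The next lemma plays the role of Clifford multiplication. For $\kappa=1$, a related Pfaffian structure of Gaussian integrals was found by Matsumoto and Shirai \cite{MS}.

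\begin{lemma}\label{lem:clifford}
Let $Q=\bigl(\dn(b_i-b_j)\bigr)$, and let $g'$ be the form with matrix $Q'=\bigl(\cn(b_i-b_j)\bigr)$. There is a difference module $W$ of rank $2n$, with linearly independent elements $\psi_1,\ldots,\psi_n$, and a morphism
\[ M_{Q'}\,\to\,W\otimes M_Q^{\odd},\qquad e^{g'}\,\mapsto\,\sum_i\psi_i\otimes x_ie^g . \]
\end{lemma}

\begin{proof}
Put $\eta_i=\sn(y-b_i)$. Take the $y$-plane modulo the periods of $\sn^2$, and remove the zeros and poles of the $\eta_i$. These $2n$ points are distinct, since $Q_{ij}\neq\pm1,\infty$ for $i\ne j$. We obtain a punctured elliptic curve, or a punctured $\CC^*$ if $\kappa^2=1$. Let $W$ be its first cohomology for $\nabla={\rm d}+\sum u_i\,{\rm dlog}\,\eta_i$, using forms that change sign under the periods as $\dn$ does. Let $m\in\LL$ act by $\eta^{-m}\sigma_m$. The Euler characteristic shows that $W$ has rank $2n$.

Let $\psi_i$ be the class of $\dn(y-b_i)\,{\rm d}y$. Suppose that a combination of these forms equals $\nabla\phi$. The residues of $\nabla$ are $\pm u_i$, so $\nabla$ raises pole orders by one, and $\phi$ has no poles. If $\kappa^2=1$, then $\phi$ also cannot grow at the ends of the cylinder, since $\nabla\phi$ would grow too. So $\phi$ is constant and changes sign, which means $\phi=0$. Our forms have distinct poles, so the $\psi_i$ are independent.

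Put $x=\eta x'$. In $W\otimes M_Q^{\odd}$, forms that are exact in $y$ for fixed $x'$ are zero. The element $u_i$ acts as $x_i'\,\partial/\partial x_i'$, and $m$ acts as $(x')^m$. Let $\ell=\sum_i\cn(y-b_i)\,x'_i$. The classical identity $\cn(a-b)=\cn a\,\cn b+\sn a\,\sn b\,\dn(a-b)$ says that $g(x)=g'(x')-\ell^2/2$. Hence
\[ \sum_i\dn(y-b_i)\,{\rm d}y\cdot x_ie^{g(x)}\,=\,-\,e^{g'(x')}\cdot e^{-\ell^2/2}\,{\rm d}_y\ell . \]
The derivative of $e^{-\ell^2/2}\,{\rm d}_y\ell$ in $x_i'$ is ${\rm d}_y\bigl(e^{-\ell^2/2}\cn(y-b_i)\bigr)$, which is exact. So this element satisfies the differential equations of $e^{g'}$. These are the defining relations of $M_{Q'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first exclude case (iv). There, Proposition \ref{prop:cauchy} and Lemma \ref{lem:clifford} apply with $\kappa=1$ and $Q'=Q$. So the irreducible module $M$ embeds in $W\otimes M^{\odd}$. Both $M$ and $M^{\odd}$ carry the spin representation of $\mathfrak{so}_{2n-1}$, which has no outer automorphisms. They are not twists of each other. By Goursat's lemma and Levi's theorem, the Lie algebra of the Galois group of $W\oplus M\oplus M^{\odd}$ has a simple subalgebra that acts irreducibly on $M^{\odd}$ and trivially on $M$. Its invariants in $W\otimes M^{\odd}$ have dimension at most $2n/v\leq1$. So they cannot contain $M$.

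Suppose that $G\neq\GL_v$. Case (ii) gives a matrix as in (a), by Proposition \ref{prop:cauchy}. Case (v) gives one as in (b), by Proposition \ref{prop:elliptic}. In case (iii), the matrix is orthogonal by Proposition \ref{prop:orth}, and its size is at least three. Also $M^\vee$ is a twist of $M$. So Lemmas \ref{lem:dual} and \ref{lem:parity} exclude quadratic forms of odd size. Thus our list contains all exceptions. It remains to identify their groups.

In (a), integrating out $y$ shows that $M$ is a twist of the twisted cohomology of the complement in $\PP^p$ of the hyperplanes $x_i=0$ and $(Z^Tx)_j=0$. Identify $x$ with the polynomial $\sum_ix_i\prod_{l\neq i}(t-b_l)$. These linear forms are multiples of its values at the $p+q+2$ points $b_i,c_j$. So the complement is the $p$th symmetric product of a punctured line, and the integrand is a product over the roots. By the K\"unneth formula, $M$ is a twist of the $p$th exterior power of a module of rank $p+q$; compare \cite{IK}. Hence $\fg\subseteq\mathfrak{sl}_{p+q}$, and we are in case (ii).

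In (b), the elements $x_ie^g$ are independent in $M^{\odd}$, as in Lemma \ref{lem:lattice}. So Lemma \ref{lem:clifford} gives a morphism $W^\vee\to{\rm Hom}(M_{Q'},M^{\odd})$ of rank at least $n$. Lift $\fg$ to the Galois Lie algebra of $W\oplus M_{Q'}\oplus M^{\odd}$. Since $M_{Q'}$ has rank at most $v$, the $\fg$-invariants in this Hom space have dimension at most one. So $\fg$ acts nontrivially on $W$. As $2n<v$, this excludes (i) and (iii), and we are in case (v).

In (c), Lemma \ref{lem:dual} excludes (i), since $v>2$. Cases (ii) and (v) would put us in (a) or (b). So we are in case (iii).
\end{proof}

\section{Algebraic Independence}\label{sec7}

The following argument applies to any invertible meromorphic solution matrices $Y_1,\ldots,Y_r$ of the modules $M_1,\ldots,M_r$ attached to $z^{(1)},\ldots,z^{(r)}$.

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Fix finitely many nonzero solutions $y_1,\ldots,y_p$ of rank one systems. Let $J=\CC[\epsilon_0,\ldots,\epsilon_d]/\langle\epsilon\rangle^{N+1}$. The Taylor polynomials of $Y_l(\mu+\epsilon)$ and $y_i(\mu+\epsilon)$ solve a difference system over $K$. Its Galois group $\mathcal G$ lies in $\GL_v(J)^r\times(J^*)^p$. We claim that $\mathcal G$ contains $\SL_v(J)^r$.

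The claim implies the theorem. Indeed, the ideal of relations over $K$ among the Taylor coefficients is stable under shifts. By (G1), it is stable under $\SL_v(J)^r$. So it is generated by relations among the Taylor coefficients of the $\det Y_l$ and the $y_i$. Finally, the determinant and any $v^2-1$ entries are birational coordinates on $\GL_v(J)$.

We begin with $N=0$. By Theorem \ref{thm:main} and the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{K90}, it suffices to show that $M_l$ is not a twist of $M_{l'}$ or of $M_{l'}^\vee$ for $l\neq l'$. We compare leading terms. In the first case, the critical points can be matched so that $\xi_i/\xi_i'$ is independent of $i$. This ratio is constant by \eqref{eq:norm}. Then \eqref{eq:rigid} puts $z^{(l)}$ and $z^{(l')}$ in one orbit. In the second case, $\xi_i\xi'_i$ is independent of $i$. Then \eqref{eq:val} gives $e_Fv_F=v/2$, so $\sum_Fh_F(a)/e_F=2$. Each nonzero summand is at least one, so each is an integer. As $A$ generates $\LL$, all $e_F$ equal $1$. Proposition \ref{prop:forms} now contradicts our assumption on $P$.

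Next let $N=1$, and put $\mathfrak s=(\mathfrak{sl}_v)^r$. Modulo scalars, ${\rm Lie}(\mathcal G)$ is an extension of $\mathfrak s$ by a submodule $\bigoplus_l\mathfrak{sl}_v\otimes E_l$, where $E_l$ is a space of linear forms in $\epsilon$. Suppose that some $E_l$ vanishes on a vector $c\neq0$. Restrict the $l$th factor to the direction $c$. The image of $\mathcal G$ in ${\rm PGL}_v(\CC[\epsilon]/\epsilon^2)$ is then a Levi subgroup, so it is conjugate to ${\rm PGL}_v(\CC)$. By (G1), the module $M_l$ has a connection $\partial_c+X$ that commutes with the shifts up to scalars; compare \cite[Proposition 2.9]{HS}.

Write $X$ in the basis of Lemma \ref{lem:split}, and let $a_{i,m}$ be the multiplier of $x^m$ on $\mathbf e_i$. Then $b=X_{ii}-X_{jj}$ satisfies
\[ \sigma_m(b)-b\,=\,\partial_c\log(a_{i,m}/a_{j,m})\qquad\text{for all }m\in\LL . \]
The right side has negative degree, so $b$ has no terms of positive degree. Let $b_0\in K'_0$ be its term of degree zero. The terms of degree $-1$, together with \eqref{eq:sym}, give
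\[ -\,{\rm d}b_0\,=\,\sum_{k=0}^d c_k\,{\rm dlog}(\xi_{i,k}/\xi_{j,k}). \]
An exact form has no residues. By \eqref{eq:val}, this says that $h_F(c)\,(\lambda_i^w-\lambda_j^w)=0$ for all $i,j$, all $F$, and all $w$ over $h_F(\mu)$. But the $\lambda^w$ are not constant, and some $h_F(c)$ is nonzero. This is a contradiction.

For general $N$, we have shown that ${\rm Lie}(\mathcal G)$ maps onto $\mathfrak s\otimes J/\langle\epsilon\rangle^2$. Since $[\mathfrak s,\mathfrak s]=\mathfrak s$, taking commutators shows that it maps onto $\mathfrak s\otimes J$. The scalars are central and $\mathfrak s\otimes J$ is perfect. So the derived algebra of ${\rm Lie}(\mathcal G)$ is $\mathfrak s\otimes J$, as claimed.
\end{proof}

For $r=1$, the proof uses only that $G=\GL_v$. It therefore also covers the bilinear and quadratic forms that are not listed in Theorem \ref{thm:main}.

\section{Physics and Statistics}\label{sec8}

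A one-loop Feynman integral with $d\geq2$ edges has $f_z=t_1+\cdots+t_d+\mathcal F(t)$, where the quadratic form $\mathcal F$ records the masses and momenta. Here $v=2^d-1$; see \cite[Section 9]{GST}. The exponents encode the space-time dimension and the powers of the propagators.

\begin{corollary}
At every kinematic point with $E_A(z)\neq0$, the one-loop master integrals have Galois group $\GL_{2^d-1}$. All entries of their period matrix but one, together with all their derivatives in the exponents, are algebraically independent over $\mathbb G$.
\end{corollary}

\begin{proof}
The support of $f_z$ contains the exponents of all $t_i$ and $t_i^2$, which are the vertices of $P$. These affinely generate $\ZZ^d$ and have a connected matroid, so the support satisfies (H). The polytope $P$ is not a simplex, and it has lattice points other than its vertices. So $g$ is neither quadratic nor bilinear.
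\end{proof}

In statistics, $z$ is positive and $f_z^st^\nu$ is the likelihood function of a scaled toric model. Its integral over the positive orthant is a marginal likelihood, and it extends meromorphically in $(s,\nu)$ \cite{BFP}. This nonzero solution of $M$ can be completed to an invertible solution matrix. So, under (H) and outside the list in Theorem \ref{thm:main}, the marginal likelihood satisfies no algebraic differential equation in the sufficient statistics, even with coefficients in $\mathbb G$. In particular, it has no closed form in terms of gamma functions.

The exceptional families make the critical equations easier to solve. In case (b), Proposition \ref{prop:torus} shows that $\Pi$ acts through signed permutations of $n$ letters. So the $2^{n-1}$ critical points are obtained from one equation of degree $n$ by extracting square roots.

Our results say nothing about coefficients with $E_A(z)=0$, and these include most Feynman integrals with several loops. There, critical points can escape along hyperplanes that are not facets of $P$, and the identity \eqref{eq:norm} no longer holds as stated. Determining $G$ on that locus remains open.

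\begin{thebibliography}{99}
\small
\bibitem{Ado} A.~Adolphson: {\em Hypergeometric functions and rings generated by monomials}, Duke Math.~J. {\bf 73} (1994).
\bibitem{ABB} C.~Am\'endola et al.: {\em The maximum likelihood degree of toric varieties}, J.~Symbolic Comput. {\bf 92} (2019).
\bibitem{And} Y.~Andr\'e: {\em Diff\'erentielles non commutatives et th\'eorie de Galois diff\'erentielle ou aux diff\'erences}, Ann.~Sci.~\'Ecole Norm.~Sup. {\bf 34} (2001).
\bibitem{Aom} K.~Aomoto: {\em Les \'equations aux diff\'erences lin\'eaires et les int\'egrales des fonctions multiformes}, J.~Fac.~Sci.~Univ.~Tokyo {\bf 22} (1975).
\bibitem{BFP} C.~Berkesch, J.~Forsg{\aa}rd and M.~Passare: {\em Euler--Mellin integrals and $A$-hypergeometric functions}, Michigan Math.~J. {\bf 63} (2014).
\bibitem{BH} F.~Beukers and G.~Heckman: {\em Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent.~Math. {\bf 95} (1989).
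\bibitem{FFK} A.~Forey, J.~Fres\'an and E.~Kowalski: {\em Arithmetic Fourier transforms over finite fields}, arXiv:2109.11961.
\bibitem{GL} O.~Gabber and F.~Loeser: {\em Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math.~J. {\bf 83} (1996).
\bibitem{GKZ} I.~Gel'fand, M.~Kapranov and A.~Zelevinsky: {\em Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.
\bibitem{GST} M.~Goertz, B.~Sturmfels and S.~Telen: {\em The logarithmic $A$-discriminant}, arXiv:2610.29204.
\bibitem{HS} C.~Hardouin and M.~Singer: {\em Differential Galois theory of linear difference equations}, Math.~Ann. {\bf 342} (2008).
\bibitem{IK} K.~Iwasaki and M.~Kita: {\em Exterior power structure on the twisted de Rham cohomology of the complements of real Veronese arrangements}, J.~Math.~Pures Appl. {\bf 75} (1996).
\bibitem{Ji} C.~Ji: {\em Convolution monodromy groups and the Shafarevich conjecture for hypersurfaces in tori}, arXiv:2408.08482.
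\bibitem{K90} N.~Katz: {\em Exponential Sums and Differential Equations}, Princeton University Press, 1990.
\bibitem{K12} N.~Katz: {\em Convolution and Equidistribution}, Princeton University Press, 2012.
\bibitem{Kr} T.~Kr\"amer: {\em Characteristic cycles and the microlocal geometry of the Gauss map, I}, Ann.~Sci.~\'Ecole Norm.~Sup. {\bf 55} (2022).
\bibitem{LaS} B.~Lawrence and W.~Sawin: {\em The Shafarevich conjecture for hypersurfaces in abelian varieties}, Ann.~of Math. {\bf 202} (2025).
\bibitem{LoS} F.~Loeser and C.~Sabbah: {\em \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment.~Math.~Helv. {\bf 66} (1991).
\bibitem{MMT} S.-J.~Matsubara-Heo, S.~Mizera and S.~Telen: {\em Four lectures on Euler integrals}, SciPost Phys.~Lect.~Notes {\bf 75} (2023).
\bibitem{MT} S.-J.~Matsubara-Heo and S.~Telen: {\em Twisted cohomology and likelihood ideals}, arXiv:2301.13579.
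\bibitem{MS} S.~Matsumoto and T.~Shirai: {\em Correlation functions for zeros of a Gaussian power series and Pfaffians}, Electron.~J.~Probab. {\bf 18} (2013).
\bibitem{Ser} J.-P.~Serre: {\em Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque {\bf 65} (1979).
\bibitem{St} R.~Steinberg: {\em Regular elements of semisimple algebraic groups}, Publ.~Math.~IH\'ES {\bf 25} (1965).
\end{thebibliography}

\end{document}
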